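\documentclass{amsart}
\usepackage{amsmath,amsfonts}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\alp}{\boldsymbol{\alpha}}
\newcommand{\sig}{\boldsymbol{\sigma}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\msum}{\sideset{}{'}\sum_\mu}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\title[Lamb Shift]{Mass and Charge Renormalization with Photons:
  A Proof of the Lamb Shift Formula in Relativistic Quantum Electrodynamics}
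\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We study the radiative level shift of a Dirac electron bound to a point
  nucleus, to first order in the fine structure constant $\alpha$ and to all
  orders in $Z\alpha$. Photons and the polarization of the vacuum are both
  included. We show that the renormalized shift exists without cut-off for
  every $Z\alpha<1$.

  We then prove, with an error bound, that for small $Z\alpha$ it is given by
  the formula of Bethe, Kroll and Lamb, and French and Weisskopf, including the
  Bethe logarithm, the constant $19/30$, and the line width.
\end{abstract}

\maketitle

\section{Introduction}

In Dirac's theory of hydrogen the states $2s_{1/2}$ and $2p_{1/2}$ have the
same energy. Lamb and Retherford \cite{LR} observed in 1947 that they are
split. The polarization of the vacuum, computed earlier by Uehling \cite{U},
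gives a small splitting of the wrong sign. Bethe \cite{B} recognized that the
main effect comes from the photons, but his non-relativistic expression still
needed a cut-off. Kroll and Lamb \cite{KL} and French and Weisskopf \cite{FW}
obtained a finite answer from the relativistic theory, as did Feynman \cite{F}
and Schwinger \cite{S}. Their formula is one of the founding results of quantum
electrodynamics (QED).

Its derivations join a non-relativistic calculation for soft photons to a Born
approximation for hard ones. They have been made systematic and carried to
higher orders, see Baranger, Bethe, and Feynman \cite{BBF}, Erickson and Yennie
\cite{EY}, and Pachucki \cite{P}. Mohr \cite{M} performed the renormalization
in the full Coulomb field and brought the result into a form suited to
numerical evaluation. (The review \cite{MPS} has many more references.) We know
of no derivation of the formula, however, in which the discarded terms are
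estimated. The issue is real: the regularized shift diverges, its parts are of
lower order in $Z\alpha$ than their sum, and the expansion in the potential
fails for soft photons.

Mathematical work has treated two halves of the problem. Hainzl and Siedentop
\cite{HS} renormalized the relativistic Hamiltonian without expanding in the
nuclear potential. They omitted the photons, required a smooth nucleus, and
estimated the resulting shift only heuristically. Later work on the no-photon
theory concerns the mean-field vacuum with a cut-off \cite{HLS,HLSo,GLS}.
Photons, on the other hand, have been treated for non-relativistic electrons.
Bach, Fr\"ohlich, and Sigal \cite{BFS} constructed the resonances with a
cut-off, and Hainzl and Seiringer \cite{HSe} studied the leading order of the
mass renormalization and the level shift. That model does not contain the
relativistic constants of the formula, and recent work \cite{Fu} finds that its
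mass renormalization breaks down at large cut-off.

Here we treat the relativistic problem with photons and with a point nucleus.
Theorem \ref{t1} shows that the renormalized shift exists for all $Z\alpha<1$.
Theorem \ref{t2}, our main result, is the Lamb shift formula for every bound
state. Its proof avoids the Born series. An exact identity (Lemma \ref{l:id})
separates the electron's emission and reabsorption of a photon into terms that
involve only the propagator of a free electron on its mass shell, and a
remainder that is quadratic in a small vector. The same identity serves for
hard and for soft photons.

The contour decomposition that we use is due to Mohr \cite{M}. The separation
into terms with zero, one, and more potentials in Section \ref{s:ex} is
standard in numerical work, see Snyderman \cite{Sn}. The free self-energy and
vertex integrals are taken from the textbooks.

We stress what is not proved. Like the classical formula, our results concern
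the first order in $\alpha$ at fixed $Z\alpha$. We do not construct a
Hamiltonian of QED. Our error term is also not optimal: the next term is
expected to be of order $\alpha(Z\alpha)^5$ \cite{BBF}.

\section{Model}

We use units with $\hbar=c=m=1$ and put $\nu:=Z\alpha\in(0,1)$. On
$L^2(\rz^3,\cz^4)$ let
\[
  D^0=\alp\cdot\bp+\beta,\qquad V=-\nu/|\bx|,\qquad D=D^0+V,
\]
where $D$ is the distinguished self-adjoint realization \cite{N,T}. It has no
spectrum in $(-1,\gamma)$, where $\gamma:=\sqrt{1-\nu^2}$. Its eigenvalues
carry the quantum numbers $n\geq1$ and
$\kappa\in\{-n,\dots,n-1\}\setminus\{0\}$. As usual $\ell=\kappa$ for
$\kappa>0$ and $\ell=-\kappa-1$ for $\kappa<0$. The letter $\psi$ always
denotes a normalized eigenfunction with definite $n$, $\kappa$, and magnetic
quantum number. It belongs to $H^{1/2+\epsilon}$ for $\epsilon<\gamma$.

We write $\Gamma_0=1$, $\Gamma_j=\alpha_j$, and $\sum'_\mu a_\mu=a_0-a_1-a_2-a_3$.
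Further, $E_\bp=\sqrt{1+\bp^2}$ and
$D_\bk=e^{i\bk\cdot\bx}De^{-i\bk\cdot\bx}=D-\alp\cdot\bk$.

A photon of mass $\lambda\ge0$ has the energy $\omega=\sqrt{\bk^2+\lambda^2}$.
For $E\in(0,1)$ and $f\in L^2$ its contribution to the self-energy is
\begin{equation}\label{sigma}
  \sigma_\lambda(\bk)=\frac1{2\omega}\msum\big(\Gamma_\mu f,
  (D_\bk-E+\omega\sgn D_\bk-i0)^{-1}\Gamma_\mu f\big).
\end{equation}
With a regulator mass $\Lambda\geq2$ the self-energy is
\begin{equation}\label{S}
  S_{\lambda,\Lambda}[f]=\frac\alpha{2\pi^2}\int_{\rz^3}
  \big(\sigma_\lambda(\bk)-\sigma_\Lambda(\bk)\big)\,d\bk ,
\end{equation}
the limit $i0$ being taken after the integration. For a free electron at rest
the same expression gives the mass shift
\begin{equation}\label{dm}
  \delta m_{\lambda,\Lambda}=\frac\alpha{2\pi}\int_0^1(1+s)
  \log\frac{s^2+(1-s)\Lambda^2}{s^2+(1-s)\lambda^2}\,ds .
\end{equation}
The renormalized self-energy is
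\begin{equation}\label{Sigma}
  \Sigma_E[f]=\lim_{\Lambda\to\infty}\Big(S_{0,\Lambda}[f]
  -\delta m_{0,\Lambda}(f,\beta f)
  -\frac{\alpha\log\Lambda}{2\pi}(f,(D-E)f)\Big).
\end{equation}
The last term vanishes if $f=\psi$ and $E$ is its eigenvalue. For bound states
only the mass is renormalized.

The vacuum polarization contributes two potentials. The first is Uehling's,
\begin{equation}\label{U}
  U(\bx)=-\frac{2\alpha\nu}{3\pi|\bx|}\int_1^\infty e^{-2|\bx|s}
  \Big(1+\frac1{2s^2}\Big)\frac{\sqrt{s^2-1}}{s^2}\,ds .
\end{equation}
The second collects all higher orders in $\nu$. With $R=(D^0-i\eta)^{-1}$ and
$G=(D-i\eta)^{-1}$ we define, for $\bx\neq0$, the radial density
\begin{equation}\label{rho}
  \rho(\bx)=\frac1{2\pi}\int_\rz\tr_{\cz^4}\big[RVRVRVR-V(\bx)^3R^4
  -RVRVGVRVR\big](\bx,\bx)\,d\eta
\end{equation}
and the Wichmann--Kroll potential
\begin{equation}\label{W}
  W(\bx)=\alpha\int_{|\by|>|\bx|}\rho(\by)
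  \Big(\frac1{|\by|}-\frac1{|\bx|}\Big)d\by .
\end{equation}
The level shift of a bound state $\psi$ with eigenvalue $E$ is
\begin{equation}\label{shift}
  \boxed{\Delta E=\Sigma_E[\psi]+(\psi,(U+W)\psi).}
\end{equation}
Section \ref{s:phys} recalls why this is the complete shift of first order in
$\alpha$.

\begin{theorem}\label{t1}
  Let $\nu\in(0,1)$, $E\in(0,1)$, and $\epsilon>0$. The limit \eqref{Sigma}
  exists for all $f\in H^{1/2+\epsilon}$, and the integrals \eqref{rho} and
  \eqref{W} converge absolutely. The forms $\Sigma_E$, $U$, and $W$ are bounded
  on $H^{1/2+\epsilon}$. In particular $\Delta E$ is finite for every bound
  state.
\end{theorem}

To state the main result, let $\phi$ be the normalized two-component
Schr\"odinger eigenfunction with the quantum numbers of $\psi$. It lies in the
kernel of
\[
  h:=\frac12\bp^2-\frac1{|\by|}+\frac1{2n^2}.
\]
We write $\langle F(h)\rangle:=\sum_{j=1}^3(p_j\phi,F(h)p_j\phi)$ and define
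\[
  \cB:=\frac{n^3}2\big\langle h\log(2h-i0)\big\rangle .
\]
The real part of $\cB$ is the Bethe logarithm.

\begin{theorem}\label{t2}
  For all $n$ and $\kappa$ there is a constant $C$ such that, for small $\nu$,
  \begin{equation}\label{lamb}
    \bigg|\Delta E-\frac{4\alpha\nu^4}{3\pi n^3}
    \Big[\delta_{\ell0}\Big(\log\frac1{\nu^2}+\frac{31}{120}\Big)
    -\cB-\frac3{8\kappa(2\ell+1)}\Big]\bigg|\leq C\alpha\nu^{4+1/8}.
  \end{equation}
\end{theorem}

For $s$-states the bracket equals $\log\nu^{-2}+\frac{19}{30}-\cB$.

\begin{corollary}\label{c1}
  Up to errors $O(\alpha\nu^{4+1/8})$,
  \begin{align}
    \Re(\Delta E_{2s_{1/2}}-\Delta E_{2p_{1/2}})
    &=\frac{\alpha\nu^4}{6\pi}\Big[\log\frac1{\nu^2}+\frac{91}{120}
      -\Re(\cB_{2s}-\cB_{2p})\Big],\label{split}\\
    -2\Im\Delta E&=\frac43\alpha\nu^4\big\langle|h|\,1_{h<0}\big\rangle .
    \label{width}
  \end{align}
  In particular $2s_{1/2}$ lies above $2p_{1/2}$ for all small $\nu$.
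\end{corollary}
\begin{proof}
  Take $n=2$ and $\kappa=\mp1$ in \eqref{lamb}, and use
  $\Im\log(x-i0)=-\pi$ for $x<0$.
\end{proof}

\section{Physical ``Derivation'' of the Level Shift}\label{s:phys}

This section explains the definitions. Nothing in it is needed for the proofs.

\subsection{The Self-Energy}
Let $f=\psi$. Then $(D_\bk-E)\psi=-\alp\cdot\bk\,\psi$, which is the
conservation of the current, and $(\psi,\alp\psi)=0$ by parity. This allows one
to combine the scalar and the longitudinal term of \eqref{sigma}:
\begin{multline*}
  \sigma_0(\bk)=\frac{(\psi,\sgn(D_\bk)\psi)}{2\bk^2}\\
  -\frac1{2|\bk|}\sum_{e}\big(\alpha_e\psi,
  (D_\bk-E+|\bk|\sgn D_\bk-i0)^{-1}\alpha_e\psi\big).
\end{multline*}
Here $e$ runs over two orthonormal vectors perpendicular to $\bk$, and
$\alpha_e=\alp\cdot e$.

The first term, integrated over $\bk$, is the unrenormalized exchange energy
with the Dirac sea that appears in the no-photon Hamiltonian of \cite{HS}. The
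second term is the second order perturbation by the transverse photons. Its
part with $D_\bk>0$ describes the emission and reabsorption of a photon. Its
part with $D_\bk<0$ accounts for the vacuum fluctuations that the electron
blocks. Together they are the Coulomb gauge expression of \cite{KL,FW}.

Without photons one has to subtract a momentum dependent operator \cite{HS}.
With photons a multiple of $\beta$ suffices.

\subsection{The Vacuum Polarization}
The density of the sea is formally
$-\frac1{2\pi}\int\tr_{\cz^4}G(\bx,\bx)\,d\eta$. Expand it in $V$. The orders
zero and two vanish by symmetry, and the first order gives \eqref{U} after
charge renormalization \cite{U,HS}. What remains is \eqref{rho}, the pointwise
counterpart of the terms $Q_3$ and $Q_4$ of \cite{HS}.

The term $V(\bx)^3R^4$ removes the spurious response to a constant potential,
as gauge invariance requires \cite{WK,RW}. In \eqref{W} the charge of $\rho$ is
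compensated at the origin, so that a distant observer sees the charge $Z$
\cite{WK}.

\subsection{The Splitting of the Levels}
The shift commutes with rotations and parity. It is therefore diagonal in each
eigenspace of $D$, and the numbers \eqref{shift} are the first order shifts
also for degenerate levels. For hydrogen the right side of \eqref{split} is the
classical value of about $1052$ MHz, and \eqref{width} is the dipole decay
rate.

\section{Proof of the Existence of the Renormalized Shift}\label{s:ex}

Every term is $\alpha$ times a function of $\nu$, and we suppress this factor
in error bounds. In this section $C$ is uniform for $\nu$ bounded away from
$1$. In momentum space $V$ has the kernel $\hat V(\bp'-\bp)$ with
$\hat V(\bq)=-\nu/(2\pi^2\bq^2)$.

We use the inequalities of Hardy, Kato, and Herbst \cite{He},
\begin{equation}\label{hardy}
  \||\bx|^{-s}f\|\leq C_s\||\bp|^sf\|,\qquad 0\le s<3/2,
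\end{equation}
and Kato's bound \cite{K}
$\||\bx|^{-1/2}R|\bx|^{-1/2}\|\leq1$, valid for all real $\eta$. By Nenciu's
resolvent formula \cite{N} the latter gives
\begin{equation}\label{nenciu}
  G=R-RVR+RVGVR,\qquad \||\bx|^{-1/2}G|\bx|^{-1/2}\|\leq(1-\nu)^{-1}.
\end{equation}
Since $\|G\|\le(\gamma^2+\eta^2)^{-1/2}$, complex interpolation yields
\begin{equation}\label{interp}
  \||\bx|^{\epsilon-1/2}G|\bx|^{\epsilon-1/2}\|\leq C(1+|\eta|)^{-2\epsilon},
  \qquad 0\leq\epsilon\leq1/2.
\end{equation}
Conjugation with $e^{i\bk\cdot\bx}$ does not affect these bounds. We abbreviate
\[
  T(\bk,\zeta)=\msum\big(\Gamma_\mu f,(D_\bk-E-\zeta)^{-1}\Gamma_\mu f\big),
  \qquad K=\sqrt{1+\eta^2+\bk^2}.
\]

\begin{lemma}\label{l:contour}
  Let $a>0$, $a\neq\omega$, and $E-a\in(-1,\gamma)$. With $\zeta=-a+i\eta$,
  \[
    \sigma_\lambda(\bk)=\frac1{2\pi}\int_\rz
    \frac{T(\bk,\zeta)}{\omega^2-\zeta^2}\,d\eta
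    +\frac{1_{\omega<a}}{2\omega}\,T(\bk,-\omega+i0).
  \]
\end{lemma}
\begin{proof}
  Use the spectral theorem. Close the contour to the left on the positive
  spectral subspace of $D_\bk$, and to the right on the negative one.
\end{proof}

\begin{lemma}\label{l:heavy}
  For $0<\epsilon\leq1/4$, $E\in(0,1)$, and $2\leq\Lambda\leq\Lambda'$,
  \[
    \Big|S_{\Lambda,\Lambda'}[f]-\frac\alpha{2\pi}\log\frac{\Lambda'}\Lambda\,
    (f,(D-E+3\beta)f)\Big|
    \leq C_\epsilon\Lambda^{-\epsilon}\|f\|^2_{H^{1/2+\epsilon}}.
  \]
\end{lemma}
\begin{proof}
  Take $a=E$ in Lemma \ref{l:contour}. Then
  $S_{\Lambda,\Lambda'}[f]=\int T\,d\mathfrak m$ with
  \[
    d\mathfrak m=\frac\alpha{4\pi^3}\Big(\frac1{\bk^2+\Lambda^2-\zeta^2}
    -\frac1{\bk^2+\Lambda'^2-\zeta^2}\Big)d\eta\,d\bk,\qquad
    |d\mathfrak m|\leq\frac{C\,d\eta\,d\bk}{\eta^2+\bk^2+\Lambda^2}.
  \]
  Also $|d\mathfrak m|\le C\Lambda'^2K^{-4}d\eta\,d\bk$, so all integrals below
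  converge absolutely. Insert \eqref{nenciu}. The free resolvent is now the
  multiplier $R_\bp=(\alp\cdot(\bp-\bk)+\beta-i\eta)^{-1}$, with norm
  $r_\bp=(1+\eta^2+(\bp-\bk)^2)^{-1/2}$.

  \emph{No potential.} We have
  $\sum'\Gamma_\mu(\alp\cdot\bq+\beta+z)\Gamma_\mu=2\alp\cdot\bq+4\beta-2z$.
  Combining the two denominators with a Feynman parameter $s$ gives the
  multiplier
  \begin{equation}\label{M}
    M(E,\bp)=\frac\alpha{2\pi}\int_0^1\big[(1-s)(\alp\cdot\bp-E)+2\beta\big]
    \log\frac{\Lambda'^2+y}{\Lambda^2+y}\,ds ,
  \end{equation}
  where $y=\frac s{1-s}+s(\bp^2-E^2)\in[0,E_\bp^2/(1-s)]$. The logarithm is
  $2\log(\Lambda'/\Lambda)+O((y/\Lambda^2)^\epsilon)$. Hence
  \begin{align*}
    M(E,\bp)&=\frac\alpha{2\pi}\log\frac{\Lambda'}\Lambda\,(D^0-E+3\beta)
    +O(\Lambda^{-2\epsilon}E_\bp^{1+2\epsilon}),\\
    \partial_EM(E,0)&=-\frac\alpha{2\pi}\log\frac{\Lambda'}\Lambda
    +O(\Lambda^{-2\epsilon}).
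  \end{align*}

  \emph{One potential.} The kernel is $-\hat V(\bp'-\bp)M_1(\bp',\bp)$ with
  $M_1=\int\sum'\Gamma_\mu R_{\bp'}R_\bp\Gamma_\mu\,d\mathfrak m$.
  Differentiating $M$ with the $\zeta$-contour fixed shows that
  $M_1(0,0)=\partial_EM(E,0)$. From
  $\|R_\bp-R_0\|\leq\min\{|\bp|r_\bp r_0,\,r_\bp+r_0\}$ we get
  \[
    \|R_{\bp'}R_\bp-R_0^2\|\leq C(E_\bp E_{\bp'})^\epsilon
    \big(r_0^{2+\epsilon}+r_\bp^{2+\epsilon}+r_{\bp'}^{2+\epsilon}\big).
  \]
  By rearrangement in $\bk$, $\int r_\bp^{2+\epsilon}|d\mathfrak m|\leq
  C\Lambda^{-\epsilon}$ uniformly in $\bp$. Thus this term equals
  $\frac\alpha{2\pi}\log(\Lambda'/\Lambda)(f,Vf)$ up to
  \[
    C\Lambda^{-\epsilon}\iint\frac{E_{\bp'}^\epsilon|\hat f(\bp')|\,
    E_\bp^\epsilon|\hat f(\bp)|}{|\bp-\bp'|^2}\,d\bp\,d\bp'
    \leq C\Lambda^{-\epsilon}\|f\|^2_{H^{1/2+\epsilon}},
  \]
  where we used \eqref{hardy} with $s=1/2$.

  \emph{Two or more potentials.} By \eqref{interp} and \eqref{hardy} the
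  integrand is at most
  $C(1+|\eta|)^{-2\epsilon}\int|\bp|^{1+2\epsilon}r_\bp^2|\hat f|^2d\bp$.
  Rearrangement gives
  \[
    \int(1+|\eta|)^{-2\epsilon}r_\bp^2\,|d\mathfrak m|
    \leq C\int_\rz\frac{(1+|\eta|)^{-2\epsilon}}{|\eta|+\Lambda}\,d\eta
    \leq C\Lambda^{-2\epsilon}.\qedhere
  \]
\end{proof}

\begin{lemma}\label{l:wk}
  The integral \eqref{rho} converges absolutely, and
  $|\rho(\bx)|\leq C\nu^3|\bx|^{-3}\log(1+1/|\bx|)$. Consequently
  $|W(\bx)|\leq C_\epsilon\nu^3|\bx|^{-1-\epsilon}$ for $0<\epsilon\leq1$.
\end{lemma}
\begin{proof}
  Put $s=|\bx|\sqrt{1+\eta^2}$. It suffices to bound the integrand by
  $C\nu^3|\bx|^{-2}/(s+s^2)$. After a dilation, which changes the mass, we may
  assume $|\bx|=1$. Then
  \[
    |R(\by,\by')|\leq C|\by-\by'|^{-2}e^{-s|\by-\by'|/2},\qquad\|G\|\leq C/s,
  \]
  and \eqref{nenciu} is unchanged. We claim that
  \begin{equation}\label{j}
    j(\by):=\int\frac{d\by'}{|\by-\by'|^2|\by'||\by'-\bx|^2}
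    \leq\frac C{|\by|^{1/2}|\by-\bx|}.
  \end{equation}
  Where $|\by'|\geq\frac12\max\{1,|\by|\}$, use $1/|\by'|\leq2|\by|^{-1/2}$ and
  $|\cdot|^{-2}*|\cdot|^{-2}=\pi^3|\cdot|^{-1}$. The remaining region
  contributes at most $C\log(2/|\by|)$ if $|\by|\leq1$, and at most
  $C|\by|^{-2}\log(2|\by|)$ otherwise. This proves \eqref{j}.

  The last term of \eqref{rho} is $(\tilde g,Gg)$, where
  $g=(VRVR)(\cdot,\bx)$ and $\tilde g$ is defined with $R^*$. By \eqref{j},
  \[
    |g(\by)|+|\tilde g(\by)|\leq
    C\nu^2|\by|^{-3/2}|\by-\bx|^{-1}e^{-s|\by-\bx|/2}.
  \]
  The parts supported in $|\by-\bx|\leq1/2$ have squared norm at most
  $C\nu^4/(1+s)$. For their pairing we use $\|G\|\leq C/s$. In the three other
  pairings we use \eqref{nenciu} and obtain $C\nu^4e^{-s/4}$.

  The first two terms of \eqref{rho} form an integral over closed polygons
  $\bx,\by_1,\by_2,\by_3$ of length $l$, with the factor
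  $\nu^3(1-\prod|\by_i|^{-1})$. By scaling, the product of the four kernel
  bounds has the integral $C/s$. With an extra factor $l$ it has the integral
  $C/s^2$. If $l\leq1$, the factor is $O(\nu^3l)$, which gives
  $C\nu^3\min\{s^{-1},s^{-2}\}$. If $l>1$, we treat its two summands
  separately. They contribute at most $C\nu^3e^{-s/4}/s$ and
  $C\nu^3e^{-s/2}\int j(\by)^2|\by|^{-1}d\by$, and the last integral is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
  We may assume $\epsilon\le1/4$. Write
  $S_{0,\Lambda}=S_{0,2}+S_{2,\Lambda}$. In $S_{0,2}$ use Lemma
  \ref{l:contour} with $a=E+1/2$ for $|\bk|<E+1/4$, and with $a=E$ otherwise.
  The contour integral is at most
  $C\|f\|^2\iint K^{-4}(1+|\eta|)^{-1}d\eta\,d\bk<\infty$.

  In the pole term only the finitely many eigenvalues $E'\leq E$ produce a
  singularity. They contribute integrals
  \[
    \int_0^{E+1/4}\frac{k\,c(k)\,dk}{k-(E-E')-i0},
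  \]
  with $\|c\|_{C^1}\leq C\|f\|^2$, because eigenfunctions decay exponentially.
  Hence $S_{0,2}$ is bounded on $L^2$.

  By \eqref{dm}, $\delta m_{\Lambda,\Lambda'}=\frac{3\alpha}{2\pi}
  \log(\Lambda'/\Lambda)+O(\Lambda^{-1})$. Lemma \ref{l:heavy} now shows that
  the limit \eqref{Sigma} exists and is attained with the error
  \begin{equation}\label{rate}
    O(\Lambda^{-\epsilon})\|f\|^2_{H^{1/2+\epsilon}}.
  \end{equation}
  Finally $|U|+|W|\leq C|\bx|^{-1-2\epsilon}$, and \eqref{hardy} applies.
\end{proof}

\section{Proof of the Lamb Shift Formula}

From now on $n$ and $\kappa$ are fixed, $E$ is the eigenvalue of $\psi$, and
$\nu$ is so small that $\gamma\geq9/10$. We write $X\simeq Y$ if
$|X-Y|\leq C\nu^{4+1/8}$. The function $T$ is taken with $f=\psi$, which frees
the letter $f$ for another use.

\subsection{The Bound States}
The explicit eigenfunctions \cite[Section 14]{BS} have the form
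$\psi(\bx)=\nu^{3/2}(\Phi_\nu,\nu X_\nu)(\nu\bx)$. Each of $\Phi_\nu(\by)$ and
$X_\nu(\by)$ is a spherical spinor times
$|\by|^{\sqrt{\kappa^2-\nu^2}-1}e^{-b|\by|}$ times a polynomial in $|\by|$. The
number $b>0$ and the coefficients are analytic in $\nu^2$ at $0$. Moreover
$\Phi_0=\phi$ and $X_0=\frac12\sig\cdot\bp\,\phi$. In particular
\begin{equation}\label{nr}
  \|\Phi_\nu-\phi\|_{H^1}+\|X_\nu-X_0\|_{H^1}\leq C\nu^2,\qquad
  E=1-\frac{\nu^2}{2n^2}+O(\nu^4).
\end{equation}
Also $\|e^{c\nu|\bx|}\bp\psi\|\leq C\nu$ and
$\|e^{c\nu|\bx|}V\psi\|\leq C\nu^2$ for some $c>0$.

Let $P_\pm(\bp)$ be the spectral projections of $D^0$. Let $\vartheta$ be
smooth and radial, with $\vartheta=1$ for $|\bp|\leq1/8$ and $\vartheta=0$ for
$|\bp|\geq1/4$. We put
\[
  \Theta=\vartheta P_+,\qquad u=\Theta\psi,\qquad f=\psi-u,\qquad
  w(\bp)=\frac1{(\nu+|\bp|)E_\bp}.
\]
Thus $u$ is the slow free electron part of $\psi$. Note that $w$ is bounded in
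$L^2$ uniformly in $\nu$.

\begin{lemma}\label{l:states}
  Let $b(\bp)$ be a matrix valued Lipschitz function supported in
  $|\bp|\leq1/4$. Then
  \begin{gather}
    |\hat f|\leq C\nu^{5/2}w,\qquad\|f\|_{H^1}\leq C\nu^{5/2},\qquad
    |([V,b]\psi)\widehat{\ }\,|\leq C\Lip(b)\,\nu^{5/2}w,\label{small}\\
    |\hat u(\bp)|\leq C\nu^{5/2}(\nu+|\bp|)^{-4},\qquad
    \nu\iint(|\bp|+|\bp'|)|\hat u(\bp)||\hat u(\bp')|\leq C\nu^5|\log\nu|,
    \label{uu}\\
    \mathcal A:=4\pi\nu|u(0)|^2=\frac{4\nu^4}{n^3}\delta_{\ell0}+O(\nu^{14/3}).
    \label{A}
  \end{gather}
\end{lemma}
\begin{proof}
  The functions $\Phi_\nu/|\by|$ and $X_\nu/|\by|$ are finite sums of terms
  $e^{-b|\by|}$ times a function that is smooth off the origin and homogeneous
  of degree at least $\gamma-2$. Their Fourier transforms are therefore
  $O((1+|\bp|)^{-1-\gamma})$. Since $\nu^{\gamma-1}$ is bounded,
  \[
    |\widehat{V\psi}|\leq C\nu^{5/2}(\nu+|\bp|)^{-2}E_\bp^{1/10}.
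  \]
  The lower components of $\widehat{V\psi}$ have an additional factor $\nu$.
  Hence $P_-\widehat{V\psi}$ obeys the same bound with an additional factor
  $\nu+|\bp|$.

  Now use $\hat\psi=-(D^0-E)^{-1}\widehat{V\psi}$ and
  $E_\bp-E\geq c(\nu+|\bp|)^2/E_\bp$. This gives
  \[
    |\hat\psi|\leq C\nu^{5/2}(\nu+|\bp|)^{-4}E_\bp^{11/10},\qquad
    |\hat f|\leq C\nu^{5/2}(\nu+|\bp|)^{-1}E_\bp^{-19/10}.
  \]
  The bounds on $f$ and \eqref{uu} follow.

  For $|\bp|\leq1$ the commutator is at most
  \[
    C\nu\Lip(b)\int\frac{\min\{|\bp-\bp'|,1\}}{|\bp-\bp'|^2}
    |\hat\psi(\bp')|\,d\bp'\leq\frac{C\Lip(b)\,\nu^{5/2}}{\nu+|\bp|}.
  \]
  For $|\bp|>1$ only $|\bp'|\leq1/4$ contributes, and we get
  $C\Lip(b)\nu^{5/2}|\bp|^{-2}$.

  Finally, the rescaled function $\nu^{-3/2}u(\cdot/\nu)$ differs from
  $(\phi,0)$ by $O(\nu)$ in $H^1$. Both have Fourier transforms
  $O((1+|\bp|)^{-4})$. Splitting the inverse Fourier transform at
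  $|\bp|=\nu^{-2/3}$ shows that their values at $0$ differ by $O(\nu^{2/3})$.
  Since $|\phi(0)|^2=\delta_{\ell0}/(\pi n^3)$, this proves \eqref{A}.
\end{proof}

\subsection{Reduction to the Mass Shell}
For given $\bk$ and $\zeta$ put $L=D_\bk-E-\zeta$. Consider the free resolvent
\[
  Q(\bp)=(\alp\cdot(\bp-\bk)+\beta-E_\bp-\zeta)^{-1},\qquad|\bp|\leq1/4,
\]
in which the bound state energy $E$ has been replaced by $E_\bp$. Define
\[
  B_\mu=Q\Gamma_\mu\Theta,\qquad g_\mu=\Gamma_\mu f-[V,B_\mu]\psi ,
\]
and define $\tilde B_\mu$, $\tilde g_\mu$ in the same way with $\bar\zeta$.

\begin{lemma}\label{l:id}
  If $Q$ and $L^{-1}$ exist, then $T=I+J+N$, where
  \begin{gather*}
    I=\msum\big[(\psi,\Gamma_\mu B_\mu\psi)
    +(\tilde B_\mu\psi,\Gamma_\mu f)\big],\\
    J=-\msum(\tilde B_\mu\psi,[V,B_\mu]\psi),\qquad
    N=\msum(\tilde g_\mu,L^{-1}g_\mu).
  \end{gather*}
\end{lemma}
\begin{proof}
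  We have $L=Q^{-1}+E_\bp-E+V$. By the Dirac equation,
  \[
    (E_\bp-E)B_\mu\psi=B_\mu(D^0-E)\psi=-B_\mu V\psi .
  \]
  Hence $LB_\mu\psi=\Gamma_\mu u+[V,B_\mu]\psi$. This means
  $\Gamma_\mu\psi=LB_\mu\psi+g_\mu$, and likewise
  $\Gamma_\mu\psi=L^*\tilde B_\mu\psi+\tilde g_\mu$. Insert the first formula
  on the right of $L^{-1}$. In the resulting term with $g_\mu$, insert the
  second on the left.
\end{proof}

We now fix
\[
  \Lambda=\nu^{-20},\qquad\lambda=\nu^7,\qquad k_1=\nu^{5/3},
\]
and apply Lemma \ref{l:contour} with $a=1/2$ for $|\bk|<1/4$ and $a=1/8$
otherwise. For a function $F(\bk,\zeta)$ we define its hard, soft, and
ultrasoft integrals by
\begin{gather*}
  \cH_\lambda[F]=\frac\alpha{4\pi^3}\iint F(\bk,\zeta)
  \Big(\frac1{\omega^2-\zeta^2}-\frac1{\bk^2+\Lambda^2-\zeta^2}\Big)
  d\eta\,d\bk,\\
  \cS_\lambda[F]=\frac\alpha{4\pi^2}\int_{k_1<|\bk|<1/4}
  \frac{F(\bk,-\omega)}\omega\,d\bk,\qquad
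  \cU_\lambda[F]=\frac\alpha{4\pi^2}\int_{|\bk|<k_1}
  \frac{F(\bk,-\omega+i0)}\omega\,d\bk .
\end{gather*}
The subscript $0$ denotes the same expressions with $\omega=|\bk|$. Thus
$S_{0,\Lambda}[\psi]=(\cH_0+\cS_0+\cU_0)[T]$.

On the contour of $\cH$ we have $|\omega^2-\zeta^2|\geq cK^2$,
$\|Q\|\leq C/K$, and $\Lip(B_\mu)\leq C/K$. At $\zeta=-\omega$ we have
$\|Q\|\leq C/\omega$, since $|E_{\bp-\bk}-E_\bp|\le|\bk|/2$ there. In that case
we also need an explicit formula. Put $p_0=E_\bp$, $v_\mu=p_\mu/E_\bp$, and
$\bn=\bk/\omega$. From $(D^0+E_\bp)\Gamma_\mu P_+=2p_\mu P_+$ we obtain
\begin{equation}\label{B}
  B_\mu=\frac{2p_\mu-(\omega+\alp\cdot\bk)\Gamma_\mu}
  {2\omega E_\bp(1-\bv\cdot\bn)-\lambda^2}\,\Theta
  =\frac{e_\mu\Theta}\omega+B'_\mu,\qquad
  e_\mu=\frac{v_\mu}{1-\bv\cdot\bn},
\end{equation}
with $\Lip(B'_\mu)\leq C$. The same holds with $\lambda$ replaced by $0$.

The terms $I$ and $J$ do not contain the resolvent of $D$, and we give the
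photon the mass $\lambda$ in them. We have $|I|\leq C\sup\|Q\|$ and
$|J|\leq C\sup\|Q\|^2$, and each $\zeta$-derivative produces one more factor
$Q$. Therefore
\begin{gather*}
  (\cH_0-\cH_\lambda)[I+J]=O(\lambda^2),\qquad
  (\cS_0-\cS_\lambda)[I+J]=O(\lambda/k_1),\\
  (\cU_0-\cU_\lambda)[I]=O(\lambda|\log\lambda|).
\end{gather*}
With $\cF=\cH_\lambda+\cS_\lambda+\cU_\lambda$, and with \eqref{rate} for
$\epsilon=1/4$, we arrive at
\begin{multline}\label{master}
  \Sigma_E[\psi]\simeq(\cH_0+\cS_0)[N]
  +\big(\cF[I]-\delta m_{0,\Lambda}(\psi,\beta\psi)\big)\\
  +\cF[J]-\cU_\lambda[J]+\cU_0[T-I].
\end{multline}
We evaluate these terms in turn.

\subsection{The Remainder}
\begin{lemma}\label{l:N}
  $(\cH_0+\cS_0)[N]\simeq0$.
\end{lemma}
\begin{proof}
  Write $L=L_0+V$. The operator $L_0$ is a normal multiplier. Suppose that a
  scalar multiplier $A>0$ satisfies $|L_0|\geq cA$ and $|V|\leq cA/2$. Then a
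  Neumann series gives
  \begin{equation}\label{res}
    |(\tilde g,L^{-1}g)|\leq C\|A^{-1/2}\tilde g\|\,\|A^{-1/2}g\|.
  \end{equation}

  \emph{Soft photons.} Take $A=|\bk|+E_\bp-1$. The eigenvalue
  $E_{\bp-\bk}-E+|\bk|$ of $L_0$ exceeds both $|\bk|$ and $E_\bp-1$. The other
  eigenvalue has modulus at least $E_\bp+E-2|\bk|$. Hence $|L_0|\geq A/2$. By
  \eqref{hardy},
  \[
    |V|\leq C\nu|\bp|\leq C\nu k_1^{-1/2}A=C\nu^{1/6}A,
  \]
  so \eqref{res} applies. By \eqref{small} and \eqref{B},
  $|\hat g_\mu|\leq C\nu^{5/2}w/|\bk|$. Since $\int w^2A^{-1}d\bp\leq
  C|\bk|^{-1/2}$, we find $|N|\leq C\nu^5|\bk|^{-5/2}$. Therefore
  \[
    |\cS_0[N]|\leq C\nu^5k_1^{-1/2}=C\nu^{25/6}.
  \]

  \emph{Hard photons.} Take $A=E_{\bp-\bk}+|\eta|$. Then $|L_0|\geq cA$ and
  $|V|\leq C\nu A$. By \eqref{res} and \eqref{small}, the terms of $N$ that
  contain a commutator are at most $C\nu^5K^{-1}\int w^2A^{-1}d\bp$. They
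  contribute $O(\nu^5\log\Lambda)$, since by rearrangement
  \[
    \sup_\bp\iint\frac{\Lambda^2\,d\eta\,d\bk}{K^3(K^2+\Lambda^2)A}
    \leq C\log\Lambda .
  \]
  It remains to treat $\sum'(\Gamma_\mu f,L^{-1}\Gamma_\mu f)$. We subtract and
  add the propagator with mass $2$. The part with masses $0$ and $2$ is at most
  $C\|f\|^2\iint K^{-4}(1+|\eta|)^{-1}d\eta\,d\bk$. The other part is
  $S_{2,\Lambda}[f]$, which is $O(\|f\|_{H^1}^2\log\Lambda)$ by Lemma
  \ref{l:heavy}. Both are $O(\nu^5|\log\nu|)$.
\end{proof}

\subsection{The Terms on the Mass Shell}
For each $\bk$, $\cF$ is an integral over a $\zeta$-contour. This contour has
the pole $-\omega$ and the negative energy poles of $Q$ on its left. It has the
pole $\omega$ and the positive energy poles on its right. That is Feynman's
prescription. Applied to products of $Q$'s, $\cF$ thus gives the free one-loop
integrals on the mass shell, with photon mass $\lambda$ and regulator mass
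$\Lambda$. We quote their values from \cite[Sections 6.3 and 7.1]{PS}.

The self-energy $\cF[\sum'\Gamma_\mu Q\Gamma_\mu]$ is the Hermitian matrix
\eqref{M} with $E=E_\bp$ and masses $\lambda,\Lambda$. On the range of $P_+$ it
acts as $\delta m_{\lambda,\Lambda}\beta$. Hence
\[
  \cF[I]=\delta m_{\lambda,\Lambda}\big[(\psi,\beta u)+(u,\beta f)\big]
  =\delta m_{\lambda,\Lambda}\big[(\psi,\beta\psi)-(f,\beta f)\big].
\]
Since $\delta m_{\lambda,\Lambda}=\delta m_{0,\Lambda}+O(\lambda)=O(|\log\nu|)$,
\eqref{small} gives
\begin{equation}\label{FI}
  \cF[I]-\delta m_{0,\Lambda}(\psi,\beta\psi)\simeq0 .
\end{equation}

For the vertex let $\bq=\bp'-\bp$ and $\tau=\bq^2-(E_{\bp'}-E_\bp)^2\geq0$.
Between $P_+(\bp')$ and $P_+(\bp)$,
\begin{equation}\label{vertex}
  -\cF\Big[\msum\Gamma_\mu Q(\bp')Q(\bp)\Gamma_\mu\Big]
  =F_1(\tau)+\tfrac12F_2(\tau)\,\beta\,\alp\cdot\bq .
\end{equation}
With $\Delta_\lambda=xy\tau+(1-z)^2+z\lambda^2$ and
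$d=\Delta_\lambda^{-1}-\Delta_\Lambda^{-1}$, the form factors are
\begin{align*}
  F_1&=\frac\alpha{2\pi}\int\Big[\log\frac{\Delta_\Lambda}{\Delta_\lambda}
  +\big(1-4z+z^2-(1-x)(1-y)\tau\big)d\Big]dx\,dz,\\
  F_2&=\frac\alpha{2\pi}\int2z(1-z)\,d\;dx\,dz .
\end{align*}
The integrals extend over $x,y,z\geq0$ with $x+y+z=1$.

Put $s=1-z$. Then $xy\leq s^2$ and $\Delta_\lambda\geq c(s^2+\lambda^2)$. For
$\tau\leq1$ this gives $|F_1(0)|+|F_1''|\leq C|\log\nu|$ and $|F_2'|\leq C$.
Up to errors $O(\nu)$ we have $F_2(0)=\alpha/(2\pi)$ and, with
$\Delta=s^2+(1-s)\lambda^2$,
\[
  -F_1'(0)=\frac\alpha{2\pi}\int_0^1\Big[\frac{s^3/3+(1-s)s}\Delta
  +\frac{(s^2+2s-2)s^3}{6\Delta^2}\Big]ds
  =\frac\alpha{3\pi}\Big(\log\frac1\lambda-\frac38\Big).
\]

\begin{lemma}\label{l:J}
  We have
  \begin{align}
    \cF[J]&\simeq\frac{\alpha\mathcal A}{3\pi}\Big(\log\frac1\lambda
    -\frac38\Big)-\frac{\alpha\nu^4}{2\pi n^3\kappa(2\ell+1)},\label{FJ}\\
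    \cU_\lambda[J]&\simeq\frac{\alpha\mathcal A}{3\pi}
    \Big(\log\frac{2k_1}\lambda-\frac56\Big).\label{UJ}
  \end{align}
\end{lemma}
\begin{proof}
  If $b$ commutes with $D^0$, then $[V,b]\psi=(D-E)b\psi$. In particular
  \begin{equation}\label{comm}
    [V,\Theta]\psi=(D-E)u=-(D-E)f .
  \end{equation}
  Apply \eqref{vertex} to both terms of the commutator in $J$, to one of them
  with $\bp'=\bp$. This yields
  \begin{multline*}
    \cF[J]=\iint\hat V(\bq)\,\hat u(\bp')^*\big[F_1(\tau)-F_1(0)
    +\tfrac12F_2(\tau)\beta\,\alp\cdot\bq\big]\hat u(\bp)\,d\bp\,d\bp'\\
    +F_1(0)(u,[V,\Theta]\psi).
  \end{multline*}
  By \eqref{comm} the last term is $F_1(0)(f,(D-E)f)=O(\nu^5|\log\nu|)$.

  Since $\tau=\bq^2(1+O(|\bp|+|\bp'|))$, we may replace $F_1(\tau)-F_1(0)$ by
  $F_1'(0)\bq^2$ and $F_2(\tau)$ by $F_2(0)$. By \eqref{uu} the error is
  $O(\nu^5\log^2\nu)$. As $-\bq^2\hat V(\bq)$ is the kernel of
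  $4\pi\nu\delta(\bx)$, the first form factor contributes $-F_1'(0)\mathcal A$.

  The second form factor multiplies
  $-\frac i2(u,\beta\,\alp\cdot(\nabla V)u)$. By Hardy's inequality, replacing
  $u$ by $\psi$ costs $C\nu\|\bp f\|\|\bp\psi\|=O(\nu^{9/2})$. By \eqref{nr}
  the result is, up to $O(\nu^6)$,
  \[
    \frac{\nu^4}2\Im\Big(\phi,\frac{\sig\cdot\by}{|\by|^3}\,
    \sig\cdot\bp\,\phi\Big)
    =-\frac{\nu^4}2\Re\Big(\phi,\frac1{r^2}\Big(\partial_r
    +\frac{1+\kappa}r\Big)\phi\Big)
    =-\frac{\nu^4}{n^3\kappa(2\ell+1)}.
  \]
  In the last step we used $4\pi|\phi(0)|^2=4/n^3$ for $\ell=0$, and
  $(\phi,r^{-3}\phi)=2/(n^3\kappa(\kappa+1)(2\ell+1))$ for $\ell>0$. This
  proves \eqref{FJ}.

  For \eqref{UJ} insert \eqref{B}. By \eqref{small}, the terms with $B'_\mu$
  are $O(\nu^{5/2}/\omega)$. They contribute $O(\nu^{5/2}k_1)=O(\nu^{25/6})$.
  The main term is $-\omega^{-2}\sum'(e_\mu u,[V,e_\mu\Theta]\psi)$. It is
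  real, and
  \[
    (e_\mu u,[V,e_\mu\Theta]\psi)=(e_\mu u,[V,e_\mu]u)
    +(e_\mu^2u,[V,\Theta]\psi).
  \]
  By \eqref{comm} the last term equals
  $-([V,e_\mu^2\Theta]\psi,f)=O(\nu^5)$. The real part of the other term is
  \[
    -\frac12\iint\hat V(\bq)\big(e_\mu(\bp')-e_\mu(\bp)\big)^2
    \hat u(\bp')^*\hat u(\bp)\,d\bp\,d\bp' .
  \]
  Now $\sum'(e_\mu(\bp')-e_\mu(\bp))^2=(\bn\cdot\bq)^2-\bq^2
  +O(\bq^2(|\bp|+|\bp'|))$. We average over the direction of $\bk$ and use
  \eqref{uu} again:
  \[
    \cU_\lambda[J]\simeq\frac{\alpha\mathcal A}{2\pi}\int_0^{k_1}
    \frac{k^2}{\omega^3}\Big(1-\frac{k^2}{3\omega^2}\Big)dk .
  \]
  Up to $O(\lambda^2/k_1^2)$, the integrals of $k^2/\omega^3$ and
  $k^4/\omega^5$ are $\log(2k_1/\lambda)-1$ and $\log(2k_1/\lambda)-4/3$. This
  gives \eqref{UJ}.
\end{proof}

\subsection{The Ultrasoft Photons}
\begin{lemma}\label{l:U}
  $\displaystyle\cU_0[T-I]\simeq\frac{4\alpha\nu^4}{3\pi n^3}
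  \Big[\delta_{\ell0}\log\frac{2k_1}{\nu^2}-\cB\Big]$.
\end{lemma}
\begin{proof}
  Write $\bk=k\bn$ with $|\bn|=1$, and $k=\nu^2t$. Let $\bar T(k)$ and
  $\bar I(k)$ be the averages over $\bn$ at $\zeta=-k$. Then
  $\cU_0[F]=\frac\alpha\pi\int_0^{k_1}k\bar F(k)\,dk$. Errors
  $O(\nu^{5/2}/|k|)$ in $\bar F$ are therefore negligible. Since
  $k_1\leq\nu^{3/2}$, so are errors $O(\nu)$.

  \emph{The term $I$.} Formula \eqref{B} with $\lambda=0$ gives
  \[
    \msum\Gamma_\mu B_\mu=\frac{\beta+k-\alp\cdot\bk}
    {kE_\bp(1-\bv\cdot\bn)}\,\Theta .
  \]
  The terms of $I$ that contain $f$ are $O(\nu^{5/2}/k)$. Since
  $P_+\beta P_+=P_+/E_\bp$ and $P_+\alp P_+=\bv P_+$, the rest is
  \[
    \Big(u,\Big[\frac1{kE_\bp^2(1-\bv\cdot\bn)}+\frac1{E_\bp}\Big]u\Big).
  \]
  We expand in $\bp$ and use \eqref{uu} and \eqref{nr}:
  \begin{equation}\label{Ibar}
    \bar I=\frac1k+1-\frac23\frac{\langle1\rangle}t+O(\nu^{5/2}/k).
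  \end{equation}

  \emph{The term $T$.} Here $L=D-E+k(1-\alp\cdot\bn)$, so that
  $L\psi=k(1-\alp\cdot\bn)\psi$. Hence the scalar and the longitudinal term
  together are
  \[
    \Re\big((1+\alp\cdot\bn)\psi,L^{-1}(1-\alp\cdot\bn)\psi\big)=1/k .
  \]
  For a unit vector $e\perp\bn$ the relation
  $D^0\alpha_e=-\alpha_eD^0+2p_e$ gives
  \[
    \alpha_e\psi=-\tfrac12L\alpha_e\psi+g_e,\qquad
    g_e=p_e\psi+\big(1-E+V+\tfrac k2(1-\alp\cdot\bn)\big)\alpha_e\psi .
  \]
  Summing over two such vectors we obtain
  \begin{equation}\label{T}
    T=\frac1k+1+\sum_e\Big[\frac12(\alpha_e\psi,g_e)
    -\big(e^{-ik\bn\cdot\bx}g_e,(D-E+k)^{-1}e^{-ik\bn\cdot\bx}g_e\big)\Big].
  \end{equation}

  Because $k_1\ll\nu$ and $\psi$ decays like $e^{-c\nu|\bx|}$, this expression
  continues analytically into the lower half of the disc with diameter
  $[0,k_1]$. (In the left entries $k$ becomes $\bar k$.) By the $i0$
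  prescription we may integrate along its semicircular boundary. The positive
  spectrum of $D$ is at least $E-\nu^2$, so on this path
  \[
    \|(D-E+k)^{-1}\|\leq C/|k| .
  \]
  We have $\|g_e\|=O(\nu)$ and
  $\|e^{-ik\bn\cdot\bx}g_e-p_e\psi\|=O(k_1)$. By \eqref{nr}, the rescaled
  vector $p_e\psi$ is $\nu(p_e\phi,0)+O(\nu^2)$. Up to negligible errors the
  bracket in \eqref{T} is therefore
  $-((p_e\phi,0),\mathsf L^{-1}(p_e\phi,0))$, where
  \[
    \mathsf L=\begin{pmatrix}
      t-\varepsilon-1/|\by|&\nu^{-1}\sig\cdot\bp\\
      \nu^{-1}\sig\cdot\bp&-2\nu^{-2}+t-\varepsilon-1/|\by|
    \end{pmatrix},\qquad\varepsilon=\frac{E-1}{\nu^2},
  \]
  and $\|\mathsf L^{-1}\|\leq C/|t|$.

  The vector $p_e\phi=ih\,(e\cdot\by)\phi$ is orthogonal to $\ker h$. On the
  rest of the spectrum $|h+t|\geq c(1+|h|)$ along our path. Hence
  $\xi=(h+t)^{-1}p_e\phi$ is bounded in $H^2$. By Hardy's inequality,
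  \[
    \mathsf L\big(\xi,\tfrac\nu2\sig\cdot\bp\,\xi\big)
    =(p_e\phi,0)+O(\nu(1+|t|))\quad\text{in }L^2 .
  \]
  So the bracket is $-(p_e\phi,\xi)$ up to $O(\nu+\nu^3/|k|)$. Averaging over
  $\bn$ gives
  \begin{equation}\label{Tbar}
    \bar T=\frac1k+1-\frac23\big\langle(h+t)^{-1}\big\rangle
    +O(\nu^{5/2}/|k|).
  \end{equation}

  \emph{Integration.} The explicit terms of \eqref{Ibar} may be integrated
  along the semicircle as well. With $t_1=k_1/\nu^2=\nu^{-1/3}$,
  \[
    \cU_0[T-I]\simeq\frac{2\alpha\nu^4}{3\pi}\int_0^{t_1}
    \Big\langle\frac h{h+t-i0}\Big\rangle dt
    =\frac{2\alpha\nu^4}{3\pi}\big\langle h\log(h+t_1)-h\log(h-i0)\big\rangle .
  \]
  Since $p_j\phi\in H^{11/8}$, the quantity $\langle|h|^{11/8}\rangle$ is
  finite. Hence $\langle h\log(1+h/t_1)\rangle=O(t_1^{-3/8})=O(\nu^{1/8})$. The
  sum rule $\langle h\rangle=2\pi|\phi(0)|^2=2\delta_{\ell0}/n^3$ completes the
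  proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
  Insert \eqref{FI}, \eqref{A}, and Lemmas \ref{l:N}, \ref{l:J}, and \ref{l:U}
  into \eqref{master}. The auxiliary parameters $\lambda$ and $k_1$ cancel, and
  \begin{equation}\label{SE}
    \Sigma_E[\psi]\simeq\frac{4\alpha\nu^4}{3\pi n^3}
    \Big[\delta_{\ell0}\Big(\log\frac1{\nu^2}+\frac56-\frac38\Big)
    -\cB-\frac3{8\kappa(2\ell+1)}\Big].
  \end{equation}

  By Lemma \ref{l:wk} with $\epsilon=1$ and Hardy's inequality,
  $|(\psi,W\psi)|\leq C\nu^3\|\bp\psi\|^2=O(\nu^5)$.

  The potential $U$ decays exponentially, is $O(\nu|\bx|^{-2})$ at the origin,
  and has the integral $-4\alpha\nu/15$. The explicit form of $\psi$ gives
  \[
    |\psi(\bx)|^2=\nu^3\big[|\phi(0)|^2+O(\nu|\bx|+\nu|\bx|^{-1/2})\big].
  \]
  Therefore
  \[
    (\psi,U\psi)=-\frac{4\alpha\nu^4}{15\pi n^3}\,\delta_{\ell0}+O(\nu^5).
  \]
  Adding this to \eqref{SE} and noting that
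  $\frac56-\frac38-\frac15=\frac{31}{120}$ proves \eqref{lamb}.
\end{proof}

\end{document}
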